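\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{enumerate}

\def\Z{\mathbb{Z}}
\def\Zhat{\widehat{\Z}}
\def\Q{\mathbb{Q}}
\def\Qbar{\overline{\Q}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\cM{\mathcal{M}}
\def\cH{\mathcal{H}}
\def\Gal{\operatorname{Gal}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\Mat{\operatorname{Mat}}
\def\im{\operatorname{im}}
\def\ord{\operatorname{ord}}
\def\rd{\operatorname{rd}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}

\title{A uniform height bound for rational points on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
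Mazur's Program B asks for the rational points on all modular curves $X_G$. We show that if $X_G$ has level $N$ and genus at least $2$, and $K$ is a number field of degree $d$, then the $j$-invariant of any non-cuspidal point of $X_G(K)$ has height at most $200\log(N\rd_K)+c(d)$, with $c(d)$ computable. Behind this is a computable bound, in terms of $d$ alone, for the index in Serre's open image theorem. The proofs combine the recent effective $abc$ theorem with a new result that is independent of it: if a non-CM elliptic curve of bounded degree has small Galois image at a large level, then its multiplicative primes and the discriminant of its field of definition are negligible compared with its height.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

Let $E$ be an elliptic curve over a number field $K$, and let $\rho_E\colon\Gal(\overline K/K)\to\GL_2(\Zhat)$ describe the Galois action on its torsion points. Serre \cite{Serre72} proved that $\im\rho_E$ is open unless $E$ has complex multiplication (CM). Mazur's Program B \cite{Mazur} seeks, for each open subgroup $G$, all curves $E/K$ with $\im\rho_E\le G$. This amounts to finding the $K$-rational points of a modular curve $X_G$.

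Mayle and Rouse \cite{MR} carried this out over $\Q$ for more than $99\%$ of the modular curves of level at most $70$, by mapping them to elliptic curves of rank $0$. Here we treat all levels and all number fields at once, with no condition on the Jacobian. Write $h$ for the absolute logarithmic Weil height and $\rd_K=|\operatorname{disc}K|^{1/[K:\Q]}$ for the root discriminant. Our main result is the following.

\begin{theorem}
\label{theorem:main}
There is a computable function $c(d)$ with the following property. Let $K$ be a number field of degree at most $d$, and let $G\le\GL_2(\Zhat)$ be an open subgroup containing $-I$, of level $N$ and genus at least $2$. Then every elliptic curve $E/K$ with $\im\rho_E\le G$ satisfies
\[
h(j(E))\le 200\log(N\rd_K)+c(d).
\]
In particular, if $G$ has surjective determinant, this bound holds for the $j$-invariant of every non-cuspidal point of $X_G(K)$.
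\end{theorem}

For fixed $K$ this leaves $N^{O(1)}$ candidate $j$-invariants. The term $\log N$ cannot be replaced by $o(\log N)$, even over $\Q$ (Section~\ref{section:ex}). The uniformity in $G$ comes from an effective open image theorem. Let $\Gamma(M)$ be the kernel of $\SL_2(\Zhat)\to\SL_2(\Z/M\Z)$.

\begin{theorem}
\label{theorem:level}
There is a computable function $M(d)$ such that $\im\rho_E\supseteq\Gamma(M(d))$ for every non-CM elliptic curve $E$ over a number field of degree at most $d$. Hence $[\GL_2(\Zhat):\im\rho_E]\le d\,M(d)^3$.
\end{theorem}

\begin{corollary}
\label{cor:B}
Given a number field $K$, one can compute a finite set $J_K\subset K$ and a finite list of open subgroups of $\GL_2(\Zhat)$ of genus at most $1$ with the following property. For every $E/K$ with $j(E)\notin J_K$, the group $\pm\im\rho_E$ is normal, with abelian quotient, in a group on the list.
\end{corollary}

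These statements use the effective $abc$ theorem for algebraic numbers of bounded degree (Theorem~\ref{theorem:abc}). That theorem bounds a height by a conductor and a field discriminant. The work of this article is to show that both are small. For $t\in\Qbar\setminus\{0,1\}$, let $E_t$ be the Legendre curve $v^2=x(x-1)(x-t)$, and put
\[
r(t)=\sum_\ell\log\ell,
\]
where $\ell$ runs over the primes that ramify in $\Q(t)$ or lie below a prime at which $t$ or $1-t$ is not a unit. We call a prime power $N=p^n>1$ \emph{exceptional} for $E/K$ if
\begin{enumerate}[(a)]
\item $E[N]$ has a Galois-stable cyclic subgroup of order $N$, or
\item $E[N]$ has a Galois-equivariant automorphism that is not scalar modulo $p$.
\end{enumerate}

\begin{theorem}
\label{theorem:ram}
For $d\ge1$ and rational $\varepsilon>0$, there is a computable $N_0(d,\varepsilon)$ with the following property. Let $[K:\Q]\le d$ and $t\in K\setminus\{0,1\}$. If $E_t$ is non-CM and some prime power $N>N_0(d,\varepsilon)$ is exceptional for $E_t/K$, then $1+r(t)\le\varepsilon h(t)$.
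\end{theorem}

\begin{remark}
Proofs of Theorem~\ref{theorem:abc} were released only in December 2026, and we use it as a black box. Theorems~\ref{theorem:main} and \ref{theorem:level} and Corollary~\ref{cor:B} depend on it. Theorem~\ref{theorem:ram} does not.
\end{remark}

\begin{remark}
The mere existence of $M(d)$ is not new. Turcas \cite{Turcas} deduced it, ineffectively, from the Bombieri--Lang conjecture in all dimensions, which follows from the results of \cite{Alpoge,OpenAI}. Moreover, Alp\"oge \cite{Alpoge} has announced that the mod $p$ image contains $\SL_2(\F_p)$ once $p>Cd^4$, for an explicit $C$. We neither use nor improve that bound. What is new, as far as we know, is Theorem~\ref{theorem:main}, Theorem~\ref{theorem:ram}, and the computability of the adelic bound, for which we need Vojta's inequality only on $\P^1$.
\end{remark}

\begin{remark}
Our constants are far too large for actual computation. We therefore fall short of the sharp form of Program B over $\Q$. For instance, we do not show that $\rho_E$ is surjective modulo every prime $p>37$.
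\end{remark}

For a fixed prime $p$, the $p$-adic part of Theorem~\ref{theorem:level} was proved ineffectively by Cadoret and Tamagawa \cite{CT}. Descriptions like Corollary~\ref{cor:B}, under hypotheses on the large primes, are due to Zywina \cite{Zywina} and to Derickx, Hashimoto, Najman and Shnidman \cite{DHNS}. According to \cite[\S1.7]{Turcas}, a preprint of Hamada proposes a deduction of Serre's uniformity over $\Q$ from a form of $abc$.

To prove Theorem~\ref{theorem:ram}, we turn an exceptional level into an isogeny $E^8\to B$, following Masser and W\"ustholz \cite{MW} and using Zarhin's trick. Its matrix on de Rham cohomology gives a point on a variety that does not depend on $N$. At a ramified prime this point is congruent to one of its conjugates, and the pair satisfies a power series relation that is also independent of $N$. An auxiliary polynomial then shows that such primes are few. The use of period relations at primes of congruence comes from the $G$-function method of Bombieri and Andr\'e \cite{Andre}; see also \cite{DO,Papas}. The resulting bound is an arithmetic counterpart of the bounds for multiplicities along diagonals used by Bakker and Tsimerman \cite{BT}.

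Section~\ref{section:back} collects the results we quote. Section~\ref{section:alg} gives the construction, and Section~\ref{section:results} deduces Theorem~\ref{theorem:ram}. We prove Theorem~\ref{theorem:level} in Section~\ref{section:images} and the remaining statements in Section~\ref{section:remaining}.

\section{Background}
\label{section:back}

Let $G(N)$ be the kernel of $\GL_2(\Zhat)\to\GL_2(\Z/N\Z)$. The \emph{level} of an open subgroup $G$ is the least $N$ with $G(N)\le G$. If $-I\in G$, the modular curve $X_G$ is a geometrically integral curve over the subfield of $\Q(\zeta_N)$ fixed by $\det G$. Over a number field $K$ containing that subfield, a curve $E/K$ with $j(E)\ne0,1728$ has $\im\rho_E$ conjugate into $G$ exactly when $j(E)\in j(X_G(K))$. The genus $g$ of $X_G$, which we call the genus of $G$, and the degree $\mu$ of its $j$-map depend only on $G\cap\SL_2(\Zhat)$. Zograf \cite{Zograf} proved that
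\begin{equation}
\label{E:zograf}
\mu\le128(g+1).
\end{equation}

For a number field $F$ and $t\in F\setminus\{0,1\}$, let $n_F(t)=[F:\Q]^{-1}\sum_{\mathfrak l}\log\operatorname{N}\mathfrak l$, summed over the primes $\mathfrak l$ at which $t$ or $1-t$ is not a unit. The following is the case of $\P^1\setminus\{0,1,\infty\}$ in the effective truncated Vojta inequality for points of bounded degree.

\begin{theorem}[\cite{Alpoge,OpenAI}]
\label{theorem:abc}
There is a computable function $a(d,\varepsilon)$ such that, whenever $[F:\Q]\le d$ and $t\in F\setminus\{0,1\}$,
\[
h(t)\le(1+\varepsilon)\bigl(n_F(t)+\log\rd_F\bigr)+a(d,\varepsilon).
\]
\end{theorem}

If $[F:\Q]\le d$, then $\log\rd_F\le d\log d+\sum_{\ell\mid\operatorname{disc}F}\log\ell$ by the usual bound for the different \cite[\S1]{Serre81}. So for $t$ of degree at most $d$, and with $a'(d)$ computable,
\begin{equation}
\label{E:abc}
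h(t)\le a'(d)\,(1+r(t)).
\end{equation}

We also need two facts about isogenies.

\begin{theorem}
\label{theorem:isog}
\begin{enumerate}[(i)]
\item \textup{\cite[Th\'eor\`eme 1.4]{GR}} If $A$ and $B$ are isogenous abelian varieties of dimension $g$ over a number field of degree at most $d$, there is an isogeny $A\to B$ of degree at most $c\max(1,h_F(A))^{c}$. Here $h_F$ is the stable Faltings height and $c$ is an explicit function of $g$ and $d$.
\item \textup{\cite[Theorem 1.1]{Pazuki}} If there is an isogeny $E\to E'$ of degree $N$, then $h(j(E'))\le h(j(E))+12\log N+10$.
\end{enumerate}
\end{theorem}

\noindent Both $h(j(E_t))$ and $h_F(E_t)$ are $O(1+h(t))$.

Let $\cM$ be the moduli scheme over $\Z[1/3]$ of principally polarized abelian varieties of dimension $8$ with a level $3$ structure that is symplectic up to a scalar. It is smooth of relative dimension $36$. Let $\cH$ be the first de Rham cohomology of the universal family, with its Gauss--Manin connection $\nabla$. The determinant $\lambda$ of the Hodge bundle is ample on the Satake compactification of $\cM_\Q$ \cite[Chapter V]{FC}. A \emph{cusp form} is a section over $\Q$ of a positive power of $\lambda$ that vanishes on the boundary. Thus the sets $\{s\ne0\}$, for $s$ a cusp form, are affine and form a basis of the topology of $\cM_\Q$.

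Cusp forms have bounded Hodge norm on $\cM(\C)$. Hodge metrics also have \emph{moderate growth} \cite[Theorem 3.1]{Mumford}: for a polarized abelian scheme over an affine complex variety, the norm of an algebraic section of $H^1_{\rm dR}$, or of its dual, is bounded by a polynomial in the absolute values of the coordinates.

The height of a point $(x_1,\dots,x_n)$ of affine space is that of $(1:x_1:\dots:x_n)$. We regard $\Qbar$ as a subfield of $\C$.

\section{Description of the construction}
\label{section:alg}

The goal of this section is Proposition~\ref{prop:linked}, which bounds the primes modulo which two isogenies of large degree can be congruent.

\begin{step} Record isogenies as points on a fixed variety. \end{step}

\noindent Let $S=\operatorname{Spec}\Z[\tfrac12,t,\tfrac1{t(1-t)}]$, let $\mathcal E\to S$ be the Legendre curve, and put $A=\mathcal E^8$. The classes of $dx/v$ and $x\,dx/v$ on the factors give a basis $e_A$ of $H^1_{\rm dR}(A/S)$. We write bases as row vectors.

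Let $N>1$ be a prime power, and let $\Mat_2(\Z)$ act diagonally on $((\Z/N\Z)^2)^8$. A subgroup $\Delta$ of this group is \emph{admissible} if it is maximal isotropic for the sum of the eight determinant pairings and, for $\nu\in\Z$,
\begin{equation}
\label{E:adm}
\nu\Mat_2(\Z)\,\Delta\subseteq\Delta\quad\Longrightarrow\quad N\mid\nu.
\end{equation}
A basis of $\mathcal E[N]$ identifies $\Delta$ with a subgroup of $A[N]$. The quotient $B=A/\Delta$ has a principal polarization, whose pullback under $f\colon A\to B$ is $N$ times the product polarization. Let $Y_\Delta$ be the finite \'etale cover of $S[1/3N]$ classifying a basis of $\mathcal E[N]$ together with a level $3$ structure on $B$. Let $y\colon Y_\Delta\to\cM$ be the map defined by $B$.

Fix a finite cover of $\cM_\Q$ by \emph{charts} $V=\{s\ne0\}$, with $s$ a cusp form. We take the charts small enough that each has a basis $e_B$ of $\cH$ and generators $y_1,\dots,y_r$ of its coordinate ring such that $dy_1,\dots,dy_{36}$ is a basis of $\Omega^1_V$. Fix a multiple $D$ of $6$ such that these data extend over $\Z[1/D]$ and the charts cover $\cM[1/D]$. None of these choices depends on $N$ or $d$.

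For a chart $V$, let $Z=S_\Q\times V\times\Mat_{16}$. Its affine coordinates are $t$, $1/(t(1-t))$, the $y_j$, and the matrix entries. For a point $z$ of $Y_\Delta$ with $y(z)\in V$, define $\varphi(z)$ by $f^*e_B=e_A\,\varphi(z)$, and put
\[
\xi(z)=(t(z),y(z),\varphi(z)).
\]
When $z\in Y_\Delta(\Qbar)$ and $\Delta$ is admissible, we call $\xi(z)\in Z(\Qbar)$ an \emph{isogeny point of level $N$}.

\begin{step} Bound the height of an isogeny point. \end{step}

\begin{lemma}
\label{lemma:height}
There is an absolute constant $c_0$ such that every isogeny point $\xi=(t,y,\varphi)$ of level $N$ has $h(\xi)\le c_0(h(t)+\log N)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a section of $\cH^{\otimes a}$ on $\cM_\Q$ with bounded Hodge norm. Let $u$ be a coordinate of $f^*\sigma$ in the basis $e_A^{\otimes a}$, so $u$ is a regular function on $Y_{\Delta,\Q}$. We first show that $h(u(z))\ll_\sigma h(t(z))+\log N$. All constants below depend only on $\sigma$.

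The map $f^*$ multiplies Hodge norms on $H^1$ by $\sqrt N$. By moderate growth on $S$, there is a positive integer $c$ such that on $Y_\Delta(\C)$ we have
\begin{equation}
\label{E:arch}
|t^c(1-t)^cu|\ll N^{a/2}\max(1,|t|)^{3c}.
\end{equation}

A nonzero integer multiple of $\sigma$ extends to the normalization in $\cM_\Q$ of the moduli stack over $\Z$. This multiple is therefore integral at every abelian variety with good reduction over a discretely valued field of characteristic $0$. Now take any extension to a component of $Y_{\Delta,\Q}$ of the $\ell$-adic Gauss valuation of $\Q(t)$. The $j$-invariant of $\mathcal E$ is integral there. After a finite extension $A$ and $B$ thus have good reduction, and $f^*$ preserves integral de Rham cohomology. If $\ell$ is odd, $e_A$ is a basis of the integral cohomology of $A$. If $\ell=2$, it differs from such a basis by an amount that depends only on $A$. So there is an integer $D'\ge1$ such that
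\[
u_1=D't^c(1-t)^cu
\]
is integral above every Gauss valuation.

Consider the $i$th coefficient of the characteristic polynomial of $u_1$ over $S_\Q$. By \eqref{E:arch} it is a polynomial in $t$ of degree at most $3ci$, and by the last paragraph it lies in $\Z[t]$. Hence $|u_1(z)|\le\max(1,|t(z)|)^{3c}$ at every finite place. Using \eqref{E:arch} at the infinite places, we obtain the claimed bound for $u_1$, and so for $u$.

Let $V=\{s\neq0\}$, and view $\lambda$ inside $\cH^{\otimes8}$. For large $k$, the sections $s^k$ and $s^ky_j$ are cusp forms, so have bounded norm. By moderate growth on $V$, after increasing $k$ the product of $s^k$ with each member of $e_B$ extends to $\cM_\Q$ and has bounded norm too. Choose a coordinate of $f^*s^k$ that is nonzero at $z$. Each $y_j(z)$ and each entry of $\varphi(z)$ is the quotient by this coordinate of a number $u(z)$ as above. The lemma follows.
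\end{proof}

\begin{step} Find a relation between congruent isogeny points. \end{step}

\noindent For a multi-index $\alpha$ in $y_1,\dots,y_{36}$ and for $i\ge0$, define matrices by $\nabla^\alpha e_B=e_BU^B_\alpha$ and $\nabla_{d/dt}^ie_A=e_AU^A_i$. By the Leibniz rule, their entries are polynomials over $\Z[1/D]$ in the coordinates, of degree $O(|\alpha|)$ and $O(i)$ respectively. Write points of $Z\times Z$ as $(t,y,\varphi,t',y',\varphi')$, and let $I$ be the ideal generated by $t'-t$ and all the $y'_j-y_j$. Put
\[
\Phi_i=\varphi\sum_{|\alpha|=i}\frac{(y'-y)^\alpha}{\alpha!}U^B_\alpha(y)-\frac{(t'-t)^i}{i!}U^A_i(t)\,\varphi',
\]
and let $\Phi=\sum_{i\ge0}\Phi_i$ and $\Phi_{<m}=\sum_{i<m}\Phi_i$. The entries of $\Phi_i$ lie in $I^i$ and have degree at most $c_1(i+1)$, for a fixed positive integer $c_1$.

Locally, let $\Omega_A$ and $\Omega_B$ be the matrices expressing $e_A$ and $e_B$ in horizontal bases. Near the zero set of $I$, Taylor's formula gives
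\begin{equation}
\label{E:taylor}
\Omega_A(t)\,\Phi\,\Omega_B(y')^{-1}=\Omega_A(t)\varphi\,\Omega_B(y)^{-1}-\Omega_A(t')\varphi'\,\Omega_B(y')^{-1}.
\end{equation}
This holds both analytically and formally. Since $f^*$ is horizontal, $\Omega_A\varphi\,\Omega_B^{-1}$ is locally constant on $Y_\Delta$.

We say that isogeny points $\xi,\xi'$ of level $N$ are \emph{linked} at a prime $\ell\nmid DN$ if the following holds for some embedding $\Qbar\to\Qbar_\ell$ and some admissible $\Delta$. There are $z,z'\in Y_\Delta(\overline\Z_\ell)$ with the same reduction such that $y(z)\in V(\overline\Z_\ell)$, $\xi=\xi(z)$ and $\xi'=\xi(z')$.

\begin{lemma}
\label{lemma:linked}
In this situation $w=(\xi,\xi')$ has coordinates in $\overline\Z_\ell$, and $t'-t$ is a non-unit dividing each $y_j'-y_j$. For $m\le\ell$ we have $\Phi_{<m}(w)\equiv0\pmod{(t'-t)^m}$.
\end{lemma}

\begin{proof}
Let $z$ and $z'$ be defined over the ring of integers $O$ of a finite extension of $\Q_\ell$. Since $Y_\Delta\to S$ is \'etale, $z$ extends to a unique $\tilde z\in Y_\Delta(O[[T]])$ with $t(\tilde z)=t+T$, and $z'$ is its value at $T=t'-t$. The coordinates of $\xi(\tilde z)$ lie in $O[[T]]$, which gives the first assertion.

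By \eqref{E:taylor}, the formal series $\Phi(\xi,\xi(\tilde z))$ is zero. Hence $\Phi_{<m}(\xi,\xi(\tilde z))$ is divisible by $T^m$. It has coefficients in $O$ because $m\le\ell$. Now put $T=t'-t$.
\end{proof}

\begin{step} Construct an auxiliary polynomial. \end{step}

\noindent Let $W$ be an irreducible closed subvariety of $(Z\times Z)_{\Qbar}$ on which $t-t'$ is not identically zero, and choose a resolution of singularities $\widetilde W\to W$. We call $W$ \emph{degenerate} if there is a zero $w_0\in\widetilde W(\C)$ of $I$ near which $\Phi$ vanishes identically.

\begin{lemma}
\label{lemma:aux}
Suppose that $W$ is not degenerate, and let $\kappa\ge1$ be an integer. There are integers $k\ge1$ and $m\ge\kappa k$, and a polynomial $F$ of degree at most $k$, such that $F|_W$ is nonzero and lies in the ideal generated by $I^m$ and the entries of $\Phi_{<m}$.
\end{lemma}

\begin{proof}
Let $R$ be the coordinate ring of $W$ and $\widehat R$ its $I$-adic completion. If $IR=R$ we take $F=1$, so suppose not.

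We claim that some $\Qbar$-linear combination $\Psi$ of the entries of $\Phi$ is not a zero divisor in $\widehat R$. Otherwise their span lies in the union of the finitely many associated primes of $\widehat R$, hence in one of them. A single nonzero element of $\widehat R$ then kills every entry. This element remains nonzero in the completed local ring of $W$ at some zero $w$ of $I$. By faithful flatness, the entries are killed by a nonzero germ of a holomorphic function at $w$. As $W$ is reduced, $\Phi$ vanishes on an open subset of $W(\C)$ whose closure contains $w$. By properness, the closure of its preimage in $\widetilde W(\C)$ contains a point $w_0$ above $w$. By the identity theorem $\Phi$ vanishes near $w_0$, contrary to hypothesis.

By the Artin--Rees lemma applied to $\Psi\widehat R$, there is $b\ge0$ such that for all $m$ and all $g\in\widehat R$,
\begin{equation}
\label{E:AR}
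\Psi g\in I^{m+b}\widehat R\quad\Longrightarrow\quad g\in I^m\widehat R.
\end{equation}
Let $R_k\subseteq R$ be the image of the polynomials of degree at most $k$. If $n=\dim W$, then $\dim R_k\asymp k^n$. Put
\[
\mathcal V_k=\Bigl\{\sum_{i\ge0}g_i\ :\ g_i\in I^iR\cap R_{k+c_1i}\Bigr\}\subseteq\widehat R.
\]
Then $R_k\subseteq\mathcal V_k$ and $\Psi\mathcal V_k\subseteq\mathcal V_{k+c_1}$.

Fix a large $k$. For $0\le j\le k$, let $m_j=\kappa k+jb$, and let $\delta_j$ be the dimension of the image of $\mathcal V_{k+jc_1}$ in $R/I^{m_j}R$. We have $\delta_k\le\dim R_{k+c_1k+c_1m_k}\le Ck^n$, with $C$ independent of $k$. So for some $j\ge1$,
\[
\delta_j-\delta_{j-1}\le Ck^{n-1}<\dim R_k.
\]
By \eqref{E:AR}, the image of $\Psi\mathcal V_{k+(j-1)c_1}$ in $R/I^{m_j}R$ has dimension at least $\delta_{j-1}$. Its codimension in the image of $\mathcal V_{k+jc_1}$ is therefore less than $\dim R_k$. Hence some nonzero $F\in R_k$ is a multiple of $\Psi$ modulo $I^{m_j}$. Take $m=m_j$.
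\end{proof}

\begin{step} Rule out degenerate subvarieties. \end{step}

\begin{lemma}
\label{lemma:deg}
If $W$ is degenerate, there is an integer $\nu\ge1$ such that $N\mid\nu$ whenever $W$ contains a pair $(\xi,\xi')$ with $\xi$ an isogeny point of level $N$.
\end{lemma}

\begin{proof}
The functions $t,t'$ define two families of elliptic curves on $\widetilde W$, and $y,y'$ define two families of abelian varieties. Within each pair, the fibres at $w_0$ are the same. On the universal cover of $\widetilde W(\C)$, trivialize $H^1(-,\Z)$ for these four families by symplectic bases that agree, within each pair, at a lift of $w_0$. Let $\pi=\pi_1(\widetilde W(\C),w_0)$, and let
\[
\theta,\theta'\colon\pi\to\SL_2(\Z)\qquad\text{and}\qquad\eta,\eta'\colon\pi\to\GL_{16}(\Z)
\]
be the monodromy representations. We let $\theta$ and $\theta'$ act diagonally on $\Z^{16}=(\Z^2)^8$.

By \eqref{E:taylor}, the holomorphic matrices $\Omega_A(t)\varphi\,\Omega_B(y)^{-1}$ and $\Omega_A(t')\varphi'\,\Omega_B(y')^{-1}$ agree near the lift of $w_0$, hence on the whole universal cover. Call this matrix $\beta$. Computing $\beta(\gamma w)$ in two ways gives $\theta(\gamma)\beta\eta(\gamma)^{-1}=\theta'(\gamma)\beta\eta'(\gamma)^{-1}$ for $\gamma\in\pi$. With $a(\gamma)=\theta'(\gamma)^{-1}\theta(\gamma)$, this reads
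\begin{equation}
\label{E:mono}
a(\gamma)\,\beta=\beta\,\eta'(\gamma)^{-1}\eta(\gamma).
\end{equation}

Suppose that $a(\gamma)=\pm1$ for all $\gamma$. Then the period maps $\tau,\tau'$ of the two elliptic families transform under $\pi$ by the same M\"obius transformations. Consider $\sup_\psi|\psi(\tau)-\psi(\tau')|$, where $\psi$ runs over the holomorphic maps from the upper half-plane to the unit disc. This function is continuous, plurisubharmonic and bounded, and it descends to $\widetilde W(\C)$. It extends plurisubharmonically to a smooth compactification, so it is constant. It vanishes at $w_0$, so $\tau=\tau'$. The period map of the Legendre family is locally injective, so $t=t'$ near $w_0$ and hence on $W$. This was excluded.

Thus the group $\mathcal N$ generated by the $a(\gamma)$ contains a non-scalar matrix. The identity
\[
\theta(\delta)^{-1}a(\gamma)\theta(\delta)=a(\delta)^{-1}a(\gamma\delta)
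\]
shows that $\theta(\pi)$ normalizes $\mathcal N$, and hence so does $\theta'(\pi)$. The functions $t$ and $t'$ agree at $w_0$ but not everywhere, so one of them is nonconstant. Therefore one of $\theta(\pi)$, $\theta'(\pi)$ has finite index in $\SL_2(\Z)$. Such a group acts irreducibly by conjugation on the matrices of trace zero, so $\mathcal N$ spans $\Mat_2(\Q)$. Choose $\nu\geq 1$ such that the $\Z$-span of $\mathcal N$ contains $\nu\Mat_2(\Z)$.

Now let $w$ be a point of the universal cover above $(\xi,\xi')$. Then $\beta(w)$ is the matrix of $f^*\colon H^1(B,\Z)\to H^1(A,\Z)$ for the isogeny defining $\xi$. By \eqref{E:mono}, the lattice $\beta(w)\Z^{16}$ is stable under $\mathcal N$, and so under $\nu\Mat_2(\Z)$. Its image in $H^1(A,\Z/N\Z)$ is the annihilator of $\ker f=\Delta$. Hence $\Delta$ is stable under $\nu\Mat_2(\Z)$, and $N\mid\nu$ by \eqref{E:adm}.
\end{proof}

\begin{step} Descend through subvarieties. \end{step}

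\begin{proposition}
\label{prop:linked}
For each integer $\kappa\ge1$ there are computable numbers $N_1(\kappa)$ and $c_2(\kappa)$ with the following property. Let $L$ be a number field, and let $\xi,\xi'\in Z(L)$ be isogeny points of level $N>N_1(\kappa)$ with $t\ne t'$. Then the primes $\ell$ at which they are linked satisfy
\[
\sum_\ell\log\ell\le[L:\Q]\Bigl(\frac{h(\xi)+h(\xi')}\kappa+c_2(\kappa)\Bigr).
\]
\end{proposition}

\begin{proof}
We build a collection of irreducible subvarieties, beginning with the components of $(Z\times Z)_{\Qbar}$. If $t=t'$ on a member $W$, or if $W$ is degenerate, we do nothing further with it. Otherwise we choose $F$ as in Lemma~\ref{lemma:aux} and adjoin the components of $W\cap\{F=0\}$. Dimensions drop, so the collection is finite. Let $N_1(\kappa)$ exceed the integers $\nu$ attached to its degenerate members.

Let $w=(\xi,\xi')$, and choose a member $W\ni w$ of least dimension. Since $t\neq t'$ and $N>N_1(\kappa)$, Lemma~\ref{lemma:deg} shows that $W$ was assigned a triple $(F,k,m)$. By minimality, $F(w)\ne0$.

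The ideal membership in Lemma~\ref{lemma:aux} is a polynomial identity on $W$ with finitely many algebraic coefficients. Choose $\ell_0\ge m$ so that they are integral above every prime $\ell>\ell_0$. Suppose that $\xi,\xi'$ are linked at such an $\ell$, and let $\mathfrak l$ be the prime of $L$ given by the embedding. By Lemma~\ref{lemma:linked}, $F(w)$ is divisible by $\mathfrak l^m$ at every place of $\Qbar$ above $\mathfrak l$. The product formula now gives
\[
\frac m{[L:\Q]}\sum_{\ell>\ell_0}\log\ell\le h(F(w))\le k\,h(w)+O_F(1).
\]
Since $m\ge\kappa k$, the inequality follows. Computability is checked in the next step.
\end{proof}

\begin{step} Check that the descent is algorithmic. \end{step}

\noindent The charts and their connection matrices are a fixed finite amount of data. Irreducible components and resolutions are computable. For non-degenerate $W$ we find $(F,k,m)$ by exhaustive search, and then read off $\ell_0$. It remains to decide degeneracy and to compute $\nu$.

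The vanishing of $\Phi$ near $w_0$ is an open and closed condition on the zero set of $I$ in $\widetilde W(\C)$. So it suffices to test one algebraic point $w_0$ on each component of that set. Near $w_0$, let $\mathbf u$ be the vector of entries of $\Omega_A(t)^{-1}\Omega_A(t')$ and $\Omega_B(y)^{-1}\Omega_B(y')$. It satisfies a known linear differential system with regular coefficients, and both matrices are the identity at $w_0$.

Each derivative of an entry of $\Phi$ is thus a computable linear form in $\mathbf u$ over the local ring of $\widetilde W$ at $w_0$. The modules spanned by the forms coming from derivatives of order at most $i$ increase with $i$. They stabilize because the ring is Noetherian, and they do so as soon as two consecutive ones agree. From then on, all further derivatives vanish at $w_0$ if the earlier ones do. This gives a finite test.

If $W$ is degenerate, a semialgebraic triangulation gives generators of $\pi$ and their images in $\pi_1(\C\setminus\{0,1\})$ under $t$ and $t'$. This determines $\theta$ and $\theta'$. We list elements of $\mathcal N$ until their span has rank $4$, and take $\nu$ to be its index in $\Mat_2(\Z)$.

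\section{Ramification results}
\label{section:results}

In this section we prove Theorem~\ref{theorem:ram}. Put $E=E_t$ and $N=p^n$. Implied constants are computable and depend only on $d$. In case (a) of the definition of an exceptional prime power, let $C$ be the cyclic subgroup. In case (b), let $\alpha$ be the automorphism. In case (b) we may assume that
\begin{equation}
\label{E:nocyclic}
\text{every Galois-stable cyclic subgroup of $E[N]$ has order at most $\sqrt N$,}
\end{equation}
since otherwise case (a) applies at a level exceeding $\sqrt N$.

\subsection{An admissible subgroup}
In case (a), take $\Delta=C^8$, which is clearly admissible.

In case (b), the four squares theorem gives a quaternion matrix $q\in\Mat_4(\Z)$ with $q^{\intercal}q=n_0\cdot1$ and $n_0\det\alpha\equiv-1\pmod N$. Take $\Delta$ to be the graph of $q\otimes\alpha\colon E[N]^4\to E[N]^4$. This map inverts the Weil pairing, so $\Delta$ is maximal isotropic. If $\nu\Mat_2(\Z)$ preserves $\Delta$, then $\nu(g\alpha-\alpha g)\equiv0\pmod N$ for all $g\in\Mat_2(\Z)$. As $\alpha$ is not scalar modulo $p$, this forces $N\mid\nu$.

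In both cases $\Delta$ is admissible and Galois-stable, so $B=E^8/\Delta$ is defined over $K$.

\subsection{The height is large}
Let $g\colon E^8\to B$ be an isogeny of degree $\nu$. Use $f$ to identify $H_1(B,\Q)$ with $H_1(E,\Q)^8$. Since $E$ is non-CM, $g$ is given by an element of $\GL_8(\Q)$, so it commutes with $\Mat_2(\Z)$. Thus $H_1(B,\Z)$ has a sublattice of index $\nu$ that is stable under $\Mat_2(\Z)$. It follows that $\nu\Mat_2(\Z)$ preserves $H_1(B,\Z)$ and $\Delta$, whence $N\mid\nu$. By Theorem~\ref{theorem:isog}(i),
\begin{equation}
\label{E:large}
\log N\ll\log(2+h(t)).
\end{equation}

\subsection{Multiplicative primes}
Let $\mathfrak l\nmid 2p$ be a prime of $K$ at which $t$ or $1-t$ is not a unit. Then $v=-\ord_{\mathfrak l}j(E)$ is positive, and $E$ becomes a Tate curve over an extension of $K_{\mathfrak l}$ of degree at most $2$.

In case (a), let $N'$ be the least power of $p$ with $N'\ge N^{1/3}$, and put $E'=E/C[N']$. In the Tate uniformization, let $s$ be the order of $C\cap\mu_N$. If $s\ge N'$, then $-\ord_{\mathfrak l}j(E')=N'v\ge N^{1/3}$. Otherwise $s<N^{1/3}$. Since $-\ord_{\mathfrak l}j(E/C)=vs^2/N$ is a positive integer, we then have $v\ge N^{1/3}$.

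In case (b), put $E'=E$. In a suitable basis of $E[N]$, the image of inertia contains $1+2v\epsilon$, where $\epsilon=\left[\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right]$. So $\alpha$ commutes with $\epsilon$ modulo $N''=N/\gcd(N,2v)$. If $N''>1$, this means that $\alpha\equiv a+b\epsilon\pmod{N''}$ with $b$ a unit. The kernel of $\alpha-a$ on $E[N'']$ is then cyclic of order $N''$ and stable under $\Gal(\overline K/K)$. By \eqref{E:nocyclic} we get $N''\le\sqrt N$, and so $2v\ge\sqrt N$.

In both cases, each such $\mathfrak l$ is a pole of $j(E)$ or of $j(E')$ of order at least $N^{1/3}/2$, and $E'$ does not depend on $\mathfrak l$. We apply Theorem~\ref{theorem:isog}(ii) and allow for the primes $2$ and $p$. The primes above which $t$ or $1-t$ fails to be a unit therefore contribute to $r(t)$ at most
\begin{equation}
\label{E:mult}
O\bigl(N^{-1/3}h(t)+\log N\bigr).
\end{equation}

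\subsection{Ramified primes}
Let $L$ be the Galois closure over $\Q$ of $K(B[3])$, so that $[L:\Q]\ll1$. Choose $z\in Y_\Delta(\Qbar)$ representing $E^8\to B$. The isogeny and the level $3$ structure are defined over $L$. Hence, for each chart $V$ containing $y(z)$, the isogeny point $\xi_V=\xi(z)$ is defined over $L$.

Let $\ell\nmid DN$ ramify in $\Q(t)$, and suppose that $t$ and $1-t$ are units above $\ell$. Choose an embedding $\Qbar\to\Qbar_\ell$ and an element $\sigma$ of the inertia group with $\sigma t\ne t$. Since $Y_\Delta$ is finite over $S[1/3N]$, the point $z$ lies in $Y_\Delta(\overline\Z_\ell)$. Since $\sigma$ is in the inertia group, $z$ and $\sigma z$ have the same reduction. Some chart $V$ contains the reduction of $y(z)$, and then $\xi_V$ and $\sigma\xi_V$ are linked at $\ell$.

There are $O(1)$ possibilities for the pair $(V,\sigma|_L)$. Suppose $N>N_1(\kappa)$. By Proposition~\ref{prop:linked} and Lemma~\ref{lemma:height}, the primes just considered contribute $O((h(t)+\log N)/\kappa+c_2(\kappa))$ to $r(t)$. Adding \eqref{E:mult} and the primes dividing $DN$, and using \eqref{E:large}, we obtain
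\[
1+r(t)\ll\bigl(\kappa^{-1}+N^{-1/3}\bigr)h(t)+\log(2+h(t))+c_2(\kappa).
\]
First choose $\kappa$ large in terms of $d$ and $\varepsilon$. By \eqref{E:large}, $h(t)$ tends to infinity with $N$ at a computable rate. So $1+r(t)\le\varepsilon h(t)$ once $N$ exceeds a computable bound. This proves Theorem~\ref{theorem:ram}. \qed

\section{Galois images}
\label{section:images}

We now prove Theorem~\ref{theorem:level}. Every elliptic curve becomes a Legendre curve over an extension of degree at most $12$. Apply Theorem~\ref{theorem:ram} in degree $12d$ with $\varepsilon<1/a'(12d)$, and compare with \eqref{E:abc}. We obtain a computable $N_2(d)$ such that
\begin{equation}
\label{E:noexc}
\begin{gathered}
\text{no prime power $N>N_2(d)$ is exceptional for a non-CM}\\
\text{elliptic curve over a number field of degree at most $d$.}
\end{gathered}
\end{equation}
Put $p_0=\max(5,N_2(60d))$, and let $E/K$ be non-CM with $[K:\Q]\le d$.

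\subsection{Large primes}
Let $p>p_0$. A subgroup of $\GL_2(\F_p)$ that does not contain $\SL_2(\F_p)$ has a subgroup of index at most $60$ lying in a Borel or a Cartan subgroup \cite[\S2]{Serre72}. If the mod $p$ image were such a group, $p$ would be exceptional over a field of degree at most $60d$. By \eqref{E:noexc}, the mod $p$ image contains $\SL_2(\F_p)$.

\subsection{Small primes}
Let $p\le p_0$, and fix a power $N>p_0$ of $p$. By \eqref{E:noexc} and the Weil pairing, the $p$-adic image $H\le\GL_2(\Z_p)$ has the following two properties.
\begin{enumerate}[(i)]
\item The group $\det H$ has index at most $d$.
\item No subgroup of index at most $60$ in $H\bmod N$ stabilizes a cyclic subgroup of order $N$, or commutes with an invertible matrix that is not scalar modulo $p$.
\end{enumerate}

We claim that every closed subgroup $H$ with these properties is open. Suppose that its image in $\operatorname{PGL}_2$ is not Zariski dense. Then some subgroup of index at most $60$ is not absolutely irreducible. This subgroup either fixes a line in $\Q_p^2$ or has a quadratic field as its commutant. In the second case, the commutant meets $\Mat_2(\Z_p)$ in a local ring $\Z_p[\alpha]$ with $\alpha$ not scalar modulo $p$, and $\alpha$ or $1+\alpha$ is invertible. Both cases contradict (ii).

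So the projective image is Zariski dense, and in particular infinite. The Lie algebra of $H$ is then stable under conjugation by $\GL_2$ and does not consist of scalars, so it contains $\mathfrak{sl}_2$. By (i) it is $\mathfrak{gl}_2$, which proves the claim.

For $n\ge2$ with $p^n\ge N$, let $\mathcal G_n$ be the finite set of subgroups of $\GL_2(\Z/p^{n+1}\Z)$ that satisfy (i) and (ii) but do not contain the kernel of reduction modulo $p^n$. Taking $p$th powers shows that a closed subgroup whose reduction modulo $p^{n+1}$ contains this kernel must contain $1+p^n\Mat_2(\Z_p)$. Hence reduction maps $\mathcal G_{n+1}$ to $\mathcal G_n$.

If every $\mathcal G_n$ were nonempty, an element of the inverse limit would contradict the claim. A finite search therefore finds $n_p$ with $\mathcal G_{n_p}=\emptyset$. The $p$-adic image of $E$ contains $1+p^{n_p}\Mat_2(\Z_p)$.

\subsection{The adelic image}
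Let $m=\prod_{p\le p_0}p^{n_p}$ and $u=|\GL_2(\Z/m\Z)|$. All prime factors of $u$ are at most $p_0$. The group $G^0=\im\rho_E\cap G(m)$ contains the $u$th power of every element of $\im\rho_E$. Let $H\le\SL_2(\Zhat)$ now denote the closed commutator subgroup of $G^0$, and $H_p$ its projection to $\SL_2(\Z_p)$.

If $p>p_0$, then $G^0\bmod p$ contains all unipotent matrices, and so contains the perfect group $\SL_2(\F_p)$. Thus $H_p$ maps onto $\SL_2(\F_p)$, and $H_p=\SL_2(\Z_p)$ by \cite[IV, \S3.4, Lemma 3]{Serre68}.

If $p\le p_0$, the projection of $G^0$ is a pro-$p$ group containing $1+p^{e_p}\Mat_2(\Z_p)$, where $e_p=n_p+\ord_pu$. Taking commutators and then $p$th powers, we see that $H_p$ is a pro-$p$ group containing every element of $\SL_2(\Z_p)$ congruent to $1$ modulo $p^{2e_p}$.

The only finite simple quotient of $H_p$ is $\operatorname{PSL}_2(\F_p)$ in the first case and $\Z/p\Z$ in the second. By Goursat's lemma, $H=\prod_pH_p$. So we may take $M(d)=\prod_{p\le p_0}p^{2e_p}$. The index bound follows because $\det(\im\rho_E)$ has index at most $d$. \qed

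\section{The remaining statements}
\label{section:remaining}

Throughout this section $M=M(d)$.

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
The CM $j$-invariants of degree at most $d$ form a computable finite set, by the theorem of Goldfeld, Gross and Zagier \cite{GZ}. We take $c(d)$ larger than their heights, and assume that $E$ is non-CM.

By Theorem~\ref{theorem:level}, the group $\Gamma=G\cap\SL_2(\Zhat)$ contains $\Gamma(M)$. Put $G_1=\Gamma\cdot G(M)$. Then $G_1\cap\SL_2(\Zhat)=\Gamma$. So $X=X_{G_1}$ is a curve over $\Q(\zeta_M)$ with the same genus $g\ge2$ as $G$, and it belongs to a computable finite list depending only on $d$.

Suppose that $\gamma\in G$ has $\det\gamma\equiv1\pmod{MN}$. The matrix $\operatorname{diag}(1,\det\gamma)$ lies in $G(MN)\subseteq G\cap G(M)$, and so $\gamma\in G_1$. Therefore $E$ gives a point $P\in X(K(\zeta_{MN}))$ with $j(P)=j(E)$. Let $\mu$ be the degree of the $j$-map of $X$. The field $F=\Q(\zeta_M)(P)$ satisfies
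\[
[F:\Q]\le dM\mu\qquad\text{and}\qquad\rd_F\le\rd_{K(\zeta_{MN})}\le MN\rd_K.
\]

We now use the argument of Elkies \cite{Elkies}. The function $t=j/1728$ on $X$ is unramified outside $\{0,1,\infty\}$. By Riemann--Hurwitz and \eqref{E:zograf}, the reduced preimage $\mathcal D$ of this set has degree
\[
\mu-(2g-2)\le\tfrac{191}{192}\,\mu.
\]
Outside a finite set of primes depending only on $X$, the point $P$ meets $\mathcal D$ wherever $t(P)$ or $1-t(P)$ is not a unit. Take $\varepsilon=10^{-5}$. Comparing heights on $X$ gives
\[
n_F(t(P))\le h_{\mathcal D}(P)+O(1)\le\bigl(\tfrac{191}{192}+\varepsilon\bigr)h(t(P))+O(1),
\]
with constants computable from $X$. Theorem~\ref{theorem:abc} then yields
\[
h(t(P))\le(1+\varepsilon)\bigl(\tfrac{191}{192}+\varepsilon\bigr)h(t(P))+(1+\varepsilon)\log\rd_F+O(1).
\]
Hence $h(t(P))\le200\log\rd_F+O(1)$, with a constant computable from $d$, and the theorem follows.
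\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Let $d=[K:\Q]$, and let $J_K$ consist of the elements of $K$ of height at most $200\log(M\rd_K)+c(d)$. This set includes the CM $j$-invariants. Our list consists of the groups that contain $-I$ and $G(M)$ and have genus at most $1$.

Suppose that $j(E)\notin J_K$, and put $G=\pm\im\rho_E$ and $G'=G\cdot G(M)$. By Theorem~\ref{theorem:main}, $G'$ is on the list. By Theorem~\ref{theorem:level}, $[G',G(M)]\subseteq\Gamma(M)\subseteq G$. So $G$ is normal in $G'$, and $G'/G$ is a quotient of the abelian group $G(M)/\Gamma(M)$.
\end{proof}

\section{Illustrative example}
\label{section:ex}

The twists of the genus $2$ curve $X_1(13)$ show that the dependence on $N$ in Theorem~\ref{theorem:main} has the right order. Since $X_0(13)\cong\P^1$, infinitely many $j\in\Q$ come from a non-CM curve $E/\Q$ with a rational $13$-isogeny. Let $\chi$ be the isogeny character, viewed as a character $\Zhat^\times\to\F_{13}^\times$. Let $G$ consist of the $\gamma\in\GL_2(\Zhat)$ that are upper triangular modulo $13$, with upper left entry $\pm\chi(\det\gamma)$.

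The group $G$ contains $-I$ and $\im\rho_E$, and has surjective determinant. Its intersection with $\SL_2(\Z)$ is $\pm\Gamma_1(13)$, so it has genus $2$. Its level $N$ divides $13$ times the conductor of $\chi^2$.

The character $\chi^2$ has order dividing $6$ and is unchanged by quadratic twists of $E$. It is therefore unramified at every prime $\ell>13$ at which $j$ and $j-1728$ are units, and so $\log N\ll1+h(j)$. By Theorem~\ref{theorem:main}, these levels are unbounded as $j$ varies. We obtain infinitely many modular curves over $\Q$ of genus $2$ that have a non-CM rational point with $h(j)\gg\log N$.

\end{document}
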